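# The Vlasov–Navier–Stokes limit of a Boltzmann mixture for large data and arbitrarily small mass ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the incompressible Vlasov–Navier–Stokes system from the hard-sphere Boltzmann equations for a gas carrying a dilute species of heavy particles, in the scaling proposed by Bernard, Desvillettes, Golse and Ricci. The data may be large and ill prepared, and the mass ratio needs no lower bound. Convergence is strong, has an explicit rate, and holds on every compact time interval on which the limit solution is smooth. At the critical mass ratio we obtain the Vlasov–Fokker–Planck–Navier–Stokes system.

## 1. Introduction

### 1.1 The problem

Let $F^\epsilon(t,x,v)$ be the density of particles and $f^\epsilon(t,x,w)$ that of gas molecules, with $x,v,w\in\mathbb R^3$. Bernard, Desvillettes, Golse and Ricci [2] introduced the scaled system

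$$
(\partial_t+v\cdot\nabla_x)F^\epsilon=\frac1\eta\mathcal D(F^\epsilon,f^\epsilon),\qquad
\Big(\partial_t+\frac w\epsilon\cdot\nabla_x\Big)f^\epsilon=\mathcal R(f^\epsilon,F^\epsilon)+\frac1{\epsilon^2}Q(f^\epsilon,f^\epsilon).\tag{1}
$$

Here $\epsilon$ is the Knudsen number and the ratio of thermal speeds. The parameter $\eta$ is both the molecule-to-particle mass ratio and the particle-to-molecule number ratio, so the particles are near vacuum. The operator $Q$ is the symmetric bilinear Boltzmann operator with kernel $|(w-w_*)\cdot\omega|$. Put

$$
\delta=\frac\eta\epsilon,\quad \alpha=\frac2{1+\eta},\quad s=(w-\epsilon v)\cdot\omega,\quad v'=v+\alpha\delta s\omega,\quad w'=w-\alpha s\omega .
$$

With $b(s)=|s|$ and $\omega\in\mathbb S^2$, the cross collision operators are

$$
\begin{aligned}
\mathcal D(F,f)(v)&=\iint b(s)\,[F(v')f(w')-F(v)f(w)]\,dw\,d\omega,\\
\mathcal R(f,F)(w)&=\iint b(s)\,[F(v')f(w')-F(v)f(w)]\,dv\,d\omega .
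\end{aligned}\tag{2}
$$

Let $M=(2\pi)^{-3/2}e^{-|w|^2/2}$, $L=-2Q(M,\cdot)$ and $f^\epsilon=M+\epsilon g^\epsilon$. We study the limit $\epsilon\to0$, $\eta/\epsilon^2\to\sigma\ge0$. The limit system is

$$
\begin{aligned}
&\partial_tF+v\cdot\nabla_xF=\kappa\,\nabla_v\cdot\big((v-u)F+\sigma\nabla_vF\big),\\
&\partial_tu+u\cdot\nabla u+\nabla q=\nu_*\Delta u+\kappa(j-nu),\qquad \nabla\cdot u=0,\\
&\partial_t\theta+u\cdot\nabla\theta=\kappa_*\Delta\theta,
\end{aligned}\tag{3}
$$

where $n=\int F\,dv$ and $j=\int vF\,dv$. With $\mathsf A=w\otimes w-\frac13|w|^2I$ and $\mathsf B=\frac12(|w|^2-5)w$, the coefficients are

$$
\kappa=\frac{16\sqrt{2\pi}}3,\qquad \nu_*=\frac1{10}\int \mathsf A:L^{-1}(\mathsf AM)\,dw,\qquad \kappa_*=\frac2{15}\int\mathsf B\cdot L^{-1}(\mathsf BM)\,dw .
$$

For $\sigma=0$, (3) is the Vlasov–Navier–Stokes system of spray theory, together with a passive temperature. For $\sigma>0$ it is the Vlasov–Fokker–Planck–Navier–Stokes system.

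### 1.2 Previous results

The limit with $\sigma=0$ was derived formally in [2], and its justification is recorded as open in [11]. Charles and Desvillettes [6] proved a small mass ratio limit in the spatially homogeneous case. Derivations such as [9, 12] start from particles in a medium that is already a fluid.

The best result on (1) that we know is that of Li and Xiong [13]. For small data and $C_0\epsilon^3\le\eta\le C_1\epsilon^2$, they construct global solutions with uniform bounds. They prove weak convergence when, in addition, $\eta=o(\epsilon^2)$.

Their solutions have the form $F^\epsilon=\mathcal M^{1/2}h$, where $\mathcal M$ is the centred Maxwellian of variance $\eta/\epsilon^2$ and $h$ is bounded in $L^\infty_tL^2_vH^2_x$. By Cauchy–Schwarz,

$$
\int|v|^2\|F^\epsilon\|_{H^2_x}\,dv\le C\eta/\epsilon^2\to0 .
$$

Every limit in that class therefore has the form $n(t,x)\delta_{v=0}$. For such a solution, the first moment of the Vlasov equation gives $nu=0$, so the drag $\kappa(j-nu)$ vanishes identically. The problem has thus remained open for solutions with moving particles or nonzero drag, even for small data and short times.

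### 1.3 The result

Let $m=e^{a\langle\cdot\rangle}$, with $a=1$ unless stated otherwise. For $\gamma=(\gamma_1,\gamma_2)$, set

$$
Z^\gamma=\partial_x^{\gamma_1}\partial_v^{\gamma_2}\ \text{ on functions of }(x,v),\qquad Z^\gamma=\partial_x^{\gamma_1}(\epsilon\partial_w)^{\gamma_2}\ \text{ on functions of }(x,w).
$$

Define

$$
\|G\|_Y^2=\sum_{|\gamma|\le3}\|mZ^\gamma G\|^2_{L^2_{x,v}},\qquad |h|_0=\int\|h(\cdot,w)\|_{L^2_x}\,m\,dw,\qquad \|h\|_X=\sum_{|\gamma|\le3}|Z^\gamma h|_0 .
$$

We identify $(\rho,u,\theta)$ with $\big(\rho+u\cdot w+\frac12\theta(|w|^2-3)\big)M\in\ker L$. Let $P$ be the $L^2(M^{-1}dw)$-orthogonal projection onto $\ker L$, and $P^\perp=I-P$. Since $P$ is given by velocity moments, it also acts on $X$.

A smooth function of position and velocity is *admissible* if all its derivatives remain bounded after multiplication by $\langle x\rangle^km^k$, for every $k$. A solution of (3) is *smooth on $[0,T]$* if all derivatives of $u$ and $\theta$ lie in $L^\infty_tL^2_x$, and all derivatives of $F$, multiplied by any $m^k$, lie in $L^\infty_tL^2_{x,v}$.

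**Theorem.** *Let $\sigma\ge0$, and let $F_{in}\ge0$ and $g_{in}$ be admissible, of any size. Let $(F,u,\theta)$ be a smooth solution of (3) on $[0,T]$ with*

$$
F(0)=F_{in},\qquad u(0)=\mathbb P\!\int wg_{in}\,dw,\qquad \theta(0)=\frac15\int(|w|^2-5)g_{in}\,dw,\tag{4}
$$

*where $\mathbb P$ is the Leray projection. There are $c_0,C>0$ with the following property. Let $0<\epsilon\le c_0$ and $\eta>0$, and let $F^\epsilon_{in}\ge0$ and $M+\epsilon g^\epsilon_{in}\ge0$ be data such that*

$$
\mathcal E:=\epsilon|\log\epsilon|+\Big|\frac\eta{\epsilon^2}-\sigma\Big|+\|F^\epsilon_{in}-F_{in}\|_Y+\|g^\epsilon_{in}-g_{in}\|_X\le c_0 .
$$

*Then (1) has a nonnegative solution on $[0,T]$ with these data, and for all $t\le T$,*

$$
\|F^\epsilon-F\|_Y+\int\big\|g^\epsilon-(-\theta,u,\theta)-W-g_\ell\big\|_{H^3_x}\,m\,dw\le C\mathcal E .\tag{5}
$$

*It is the only nonnegative solution with these data that satisfies (5). The acoustic wave $W\in\ker L$, defined in Section 4, and the initial layer $g_\ell=e^{-tL/\epsilon^2}P^\perp g_{in}$ obey*

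$$
\|W(t)\|_{W^{3,\infty}_x}\le C(1+t/\epsilon)^{-1},\qquad \|g_\ell(t)\|_X\le C(1+t/\epsilon^2)^{-2}.
$$

*If $\nabla\cdot\int wg_{in}\,dw=0$ and $\int|w|^2g_{in}\,dw=0$, then $W=0$ and $\epsilon|\log\epsilon|$ may be replaced by $\epsilon$.*

For example, take any $0\le F^\epsilon_{in}=F_{in}\in C_c^\infty$. Let the gas start from the local Maxwellian with density, velocity and temperature $(1+\epsilon\rho_{in},\epsilon u_{in},1+\epsilon\theta_{in})$, where $\rho_{in},u_{in},\theta_{in}$ are arbitrary Schwartz functions. Then $\mathcal E\le C\epsilon|\log\epsilon|+|\eta/\epsilon^2-\sigma|$.

**What is new.**

1. The limit has a general particle distribution and nonzero drag.
2. There is no smallness assumption on the limit solution, and convergence holds throughout its smooth lifespan.
3. There is no lower bound on $\eta$, so the whole regime $\eta=o(\epsilon^2)$ of [2] is covered.
4. Convergence is strong and quantitative.
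5. The critical regime $\eta\sim\sigma\epsilon^2$ is included and produces the Fokker–Planck term.

We treat elastic hard spheres only. Our constants depend on $T$, so the bounds of [13], which are uniform in time, are not contained in our theorem.

**Remark on the hypothesis.** Smooth solutions with data (4) exist locally by the standard energy method. Let $\|F\|_{k,a}$ be the $H^k_{x,v}$ norm with weight $e^{a\langle v\rangle}$. Since $v\cdot\nabla m\ge0$, for $k\ge3$ one has

$$
\begin{aligned}
\tfrac d{dt}\|F\|_{k,a}&\le C(1+\|u\|_{H^k})\|F\|_{k,a},\\
\tfrac d{dt}\|u\|^2_{H^k}+\nu_*\|\nabla u\|_{H^k}^2&\le C(\|u\|_{H^3}+\|F\|_{k,a})(1+\|u\|_{H^k}^2).
\end{aligned}
$$

These estimates close locally for $k=3$, and then propagate every $k$ and $a$ on the same interval.

### 1.4 Method

We use the idea of Sotirov and Yu [14] for a mixture with one species near vacuum. The symmetric two-species energy degenerates in that situation. They therefore evolve the dilute species by its own linear Boltzmann equation and treat it as a source for the background gas. A microscopic cancellation makes the source smaller than it appears, and the joint conservation laws determine its action on the fluid modes. Lemma 1 and formula (21) are our versions of these two facts.

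The Maxwellian weight for the dilute species, used in [13, 14], collapses when $\eta/\epsilon^2\to0$. We replace it by a fixed exponential weight and do not linearize the particle equation. The main new estimate, Lemma 3, uses the positivity of the *full* gas density to control $\eta^{-1}\mathcal D(\cdot,f^\epsilon)$ uniformly in $\eta$. Derivatives are handled by the Galilean pair $(\partial_v,\epsilon\partial_w)$.

The gas remainder is split into a Gaussian part and a strongly damped part. This device is due to Caflisch [5], Gualdani–Mischler–Mouhot [10] and Briant–Merino-Aceituno–Mouhot [4]. For a single gas, convergence on the whole fluid lifespan is due to Gallagher–Tristani and Gervais [8].

Throughout, $\eta\le(\sigma+1)\epsilon^2$ and $\epsilon,\delta\le1/20$. In particular

$$
\delta\epsilon=\eta,\qquad \delta\le C\epsilon,\qquad \delta^2\le C\eta .
$$

Constants are independent of $\epsilon$ and $\eta$ unless a subscript says otherwise.

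## 2. The cross collision operators

In this section $a>0$ is arbitrary. We also allow the truncated kernels $b(s)=\min(|s|,N)$, $1\le N\le\infty$. Constants do not depend on $N$.

### 2.1 Identities

The map $(v,w)\mapsto(v',w')$ is a linear involution that sends $s$ to $-s$. Hence

$$
\int\mathcal D(F,f)\phi\,dv=\iiint bFf\,[\phi(v')-\phi(v)],\qquad \int\mathcal R(f,F)\phi\,dw=\iiint bFf\,[\phi(w')-\phi(w)].\tag{6}
$$

It preserves $\epsilon v+\eta w$ and $\epsilon^2|v|^2+\eta|w|^2$, so

$$
\int\mathcal R\,dw=0,\qquad \eta\int w\mathcal R\,dw=-\epsilon\int v\mathcal D\,dv,\qquad \eta\int|w|^2\mathcal R\,dw=-\epsilon^2\int|v|^2\mathcal D\,dv.\tag{7}
$$

Put $\lambda=\frac{1+\eta}{1-\eta}$ and $\beta=\alpha\lambda=1+\lambda$. We have $(w'-\epsilon v)\cdot\omega=-s/\lambda$ and $(w-\epsilon v')\cdot\omega=s/\lambda$. Change variables $w\mapsto w'$ in the gain term of $\mathcal D$, and $v\mapsto v'$ in that of $\mathcal R$. Both Jacobians have modulus $1/\lambda$, and we obtain

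$$
\mathcal D(G,h)(v)=\iint h(w)\,[\lambda b(\lambda s)G(v-\beta\delta s\omega)-b(s)G(v)]\,dw\,d\omega,\tag{8}
$$

$$
\mathcal R(h,G)(w)=\iint G(v)\,[\lambda b(\lambda s)h(w-\beta s\omega)-b(s)h(w)]\,dv\,d\omega.\tag{9}
$$

Note that

$$
0\le\lambda b(\lambda s)-b(s)\le C\eta\,b(s).\tag{10}
$$

All collisions are invariant under the translations $v\mapsto v+e$, $w\mapsto w+\epsilon e$. Thus for $\mathcal B\in\{\mathcal D,\mathcal R,Q\}$, and for the gain and loss parts separately,

$$
Z^\gamma\mathcal B(h,k)=\sum_{\gamma'+\gamma''=\gamma}\binom\gamma{\gamma'}\mathcal B(Z^{\gamma'}h,Z^{\gamma''}k).\tag{11}
$$

The commutator of $Z^\gamma$ with $v\cdot\nabla_x$, or with $\epsilon^{-1}w\cdot\nabla_x$, is a combination of operators $Z^{\gamma'}$ with $|\gamma'|=|\gamma|$. Its coefficients do not depend on $\epsilon$.

We state the bilinear bounds for functions of velocity alone. Their proofs apply to functions of $x$ as well, with absolute values replaced by Sobolev norms, by Minkowski's inequality and

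$$
\|hk\|_{L^2_x}\le C\|h\|_{H^i_x}\|k\|_{H^l_x}\qquad(i,l\ge0,\ i+l\ge2).\tag{12}
$$

A factor independent of $x$, such as $M$, is measured in $L^\infty_x$.

Below we write $y=v\cdot\omega$ and $p=w\cdot\omega$, so that $s=p-\epsilon y$.

### 2.2 The source in the gas equation

**Lemma 1 (microscopic cancellation).**

$$
\|m\mathcal R(h,G)\|_{L^1}\le C\|\langle w\rangle mh\|_{L^1}\|mG\|_{L^2},\qquad \|m\mathcal R(M,G)\|_{L^1}\le C\epsilon\|mG\|_{L^2}.
$$

*Proof.* Since $|1-\alpha|\le1$, we have $|w'|\le|w|+2\epsilon|v|$, so $m(w')\le m(w)e^{2a\epsilon|v|}$. Apply the collision involution to the gain term. The first bound then follows from $b\le C\langle w\rangle\langle v\rangle$ and Cauchy–Schwarz in $v$.

For the second bound, the $\omega$-component of $w-\beta s\omega$ is $-(\lambda p-\beta\epsilon y)$. Since $M$ is radial,

$$
M(w-\beta s\omega)=M(w+k),\qquad k=((\lambda-1)p-\beta\epsilon y)\omega .
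$$

Here $|k|\le C\epsilon(|w|+|v|)$, and $|w+\vartheta k|\ge|w|-3\epsilon|v|$ for $0\le\vartheta\le1$. Use (10) and $M(z)+|\nabla M(z)|\le Ce^{-2a|z|}$. The bracket in (9) is then bounded in modulus by

$$
C\epsilon\langle w\rangle^2\langle v\rangle^2e^{-2a|w|+6a\epsilon|v|}.
$$

Integrate against $m(w)|G(v)|$ and use Cauchy–Schwarz. ∎

Let $|\cdot|_+$ and $X_+$ be defined like $|\cdot|_0$ and $X$, with weight $\langle w\rangle m$. For $\gamma\ne0$, $Z^\gamma M$ is zero or carries a factor $\epsilon$. Lemma 1, (11) and (12) therefore give

$$
\|\mathcal R(h,G)\|_X\le C\|h\|_{X_+}\|G\|_Y,\qquad \|\mathcal R(M,G)\|_X\le C\epsilon\|G\|_Y.\tag{13}
$$

### 2.3 The particle operator

Define

$$
\varphi(r)=b(r)\min(r,1/\delta),\qquad \Lambda(v)=1+\varphi(\epsilon|v|).
$$

The function $\varphi$ is nondecreasing, with $\varphi(2r)\le4\varphi(r)$ and $\varphi(r)\le r^2$. We have

$$
b(r)\le1+\varphi(r),\qquad 1+\varphi(r+r')\le C\langle r'\rangle^2(1+\varphi(r)).\tag{14}
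$$

**Lemma 2.** *For $\tau\in\{-\frac12,0\}$,*

$$
\|\Lambda^\tau m\,\mathcal D(G,h)\|_{L^2}\le C\delta\,\|mh\|_{L^1}\,\big\|\Lambda^{\tau+1}m\,(|G|+|\nabla_vG|)\big\|_{L^2}.
$$

*Proof.* Let $v_\vartheta=v-\vartheta\beta\delta s\omega$ and

$$
G^\sharp=|G(v_0)|+|G(v_1)|+\int_0^1|\nabla G(v_\vartheta)|\,d\vartheta .
$$

Then $|G(v_1)-G(v_0)|\le C\min(\delta|s|,1)G^\sharp$. By (8), (10) and (14),

$$
|\mathcal D(G,h)|\le C\delta\iint|h|\,(1+\varphi(|s|))\,G^\sharp\le C\delta\,\Lambda(v)\iint\langle w\rangle^2|h|\,G^\sharp\,dw\,d\omega .
$$

Now $v_\vartheta=v+\vartheta\beta\eta y\omega-\vartheta\beta\delta p\omega$. So $v\mapsto v_\vartheta$ has Jacobian at least $1$, and $|v|\le|v_\vartheta|+3\delta|w|$. Consequently

$$
(\Lambda^{\tau+1}m)(v)\le C\langle w\rangle^2e^{3a\delta|w|}(\Lambda^{\tau+1}m)(v_\vartheta).
$$

Minkowski's inequality in $(w,\omega,\vartheta)$ finishes the proof. ∎

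**Crude bounds.** The same changes of variables bound the gain and loss parts of $\mathcal D$ and $\mathcal R$ separately, in the norms of Lemmas 1 and 2, without derivatives or small factors. For a bounded kernel no weight is lost. For a kernel bounded by $s^2/N$, such as $|s|-\min(|s|,N)$, the constant is $C/N$ and the weights $\langle v\rangle^2$ and $\langle w\rangle^2$ are lost.

**Lemma 3.** *Let $f=M+\epsilon g\ge0$ with $\|mg\|_{L^1}\le B$. If $\epsilon$ is small depending on $B$, then*

$$
\frac1\eta\int\mathcal D(G,f)\,G\,m^2\,dv\le\int\Big[C_B\Lambda-\frac c\epsilon(\Lambda-2)_+\Big]G^2m^2\,dv .
$$

*Proof.* Put $\mu=m^2$ and

$$
\Phi(s)=b(s)\,[\mu(v+\alpha\delta s\omega)-\mu(v)].
$$

Use (6), $f\ge0$ and $2G(v)G(v')\le G(v)^2+G(v')^2$. This gives

$$
2\int\mathcal D(G,f)G\mu\,dv\le\int G^2\Big(\iint f\,\Phi(s)\,dw\,d\omega\Big)dv+\int\mathcal D(1,f)\,G^2\mu\,dv .
$$

By (8), (10) and (14), $\mathcal D(1,f)\le C_B\eta\Lambda$. It remains to estimate $\iint f\Phi$.

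*A bound for all $v$.* We claim that

$$
\Phi(s)\le\alpha\delta\,b(p)p\;\omega\cdot\nabla\mu(v)+C\delta^2m(w)\mu(v).\tag{15}
$$

Both sides are even in $\omega$, so assume $y\ge0$. Then $s\le p$ and $\omega\cdot\nabla\mu(v)\ge0$.

If $\epsilon y\le|p|$, set $s_0=s$. Otherwise set $s_0=\min(p,0)$. In the second case $-2\epsilon y\le s\le s_0\le0$, so

$$
0\le y+\alpha\delta s\le y+\alpha\delta s_0\le y .
$$

Since $b(s)\ge b(s_0)$ and $\mu$ is radially increasing, $\Phi(s)\le\Phi(s_0)$.

In both cases, then, $\Phi(s)\le\Phi(s_0)$, $s_0\le p$ and $|s_0|\le2|w|$. Taylor's formula gives

$$
\Phi(s_0)\le\alpha\delta\,b(s_0)s_0\;\omega\cdot\nabla\mu(v)+C\delta^2|w|^3e^{8a\delta|w|}\mu(v).
$$

The function $r\mapsto b(r)r$ is increasing, so (15) follows.

Let $\Omega\subset\mathbb R^3\times\mathbb S^2$ be invariant under $w\mapsto-w$. The first term on the right of (15) is odd in $w$, so its integral against $M$ over $\Omega$ vanishes. Using $f\ge0$ again, we get

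$$
\iint_\Omega f\Phi\le C_B(\delta\epsilon+\delta^2)\mu\le C_B\eta\mu .
$$

For $\epsilon|v|<1$ we use this with $\Omega=\mathbb R^3\times\mathbb S^2$.

*Friction for $\epsilon|v|\ge1$.* Let $\Omega_0=\{|w|\le\frac14,\ |y|\ge\frac12|v|\}$, and apply the last bound to its complement. On $\Omega_0$, again taking $y\ge0$, we have $-2\epsilon y\le s\le-\epsilon|v|/4$. Thus $y'=v'\cdot\omega$ satisfies $0\le y'\le y-\eta|v|/4$, and

$$
\langle v\rangle-\langle v'\rangle\ge\frac{y(y-y')}{2\langle v\rangle}\ge c\eta|v| .
$$

Hence on $\Omega_0$,

$$
\Phi(s)\le-c\,b(\epsilon|v|)\min(\eta|v|,1)\,\mu=-c\,\delta\,\varphi(\epsilon|v|)\,\mu .
$$

Also $\iint_{\Omega_0}f\ge c$ when $\epsilon B$ is small. Altogether,

$$
\eta^{-1}\iint f\Phi\le\big[C_B-c\,\epsilon^{-1}\varphi(\epsilon|v|)\mathbf 1_{\epsilon|v|\ge1}\big]\mu .
$$

Since $\varphi(\epsilon|v|)\mathbf 1_{\epsilon|v|\ge1}\ge(\Lambda-2)_+$, the lemma follows. ∎

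## 3. The gas collision operator

Let

$$
\|h\|_{\mathcal H}^2=\sum_{|\gamma|\le3}\|M^{-1/2}Z^\gamma h\|^2_{L^2_{x,w}},
$$

and let $\mathcal H_\pm$ carry the additional weight $\langle w\rangle^{\pm1/2}$. By Cauchy–Schwarz, $\|h\|_{X_+}\le C\|h\|_{\mathcal H}$.

We use the following classical facts about hard spheres [7]. We have $PQ=0$ and $L=\nu-K$, where $\nu_0\langle w\rangle\le\nu(w)\le C\langle w\rangle$ and all derivatives of $\nu$ of positive order are bounded. The kernel of $K$ is

$$
k(w,w_*)=c_1|\xi|^{-1}e^{-(w\cdot\xi)^2/(2|\xi|^2)}-c_2|\xi|M(w),\qquad\xi=w_*-w .
$$

The operator $K$ is bounded on $L^2(M^{-1}dw)$. Differentiating the kernel at fixed $\xi$ shows that it is also bounded on $\mathcal H$. Finally, $L$ is self-adjoint on $L^2(M^{-1}dw)$, and

$$
\int Lh\,h\,M^{-1}dw\ge c\int\langle w\rangle|P^\perp h|^2M^{-1}dw.\tag{16}
$$

The standard bilinear estimates are

$$
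\begin{aligned}
\|Q(h,k)\|_X&\le C\big(\|h\|_{X_+}\|k\|_X+\|h\|_X\|k\|_{X_+}\big),\\
\|Q(h,k)\|_{\mathcal H_-}&\le C\big(\|h\|_{\mathcal H_+}\|k\|_{\mathcal H}+\|h\|_{\mathcal H}\|k\|_{\mathcal H_+}\big).
\end{aligned}\tag{17}
$$

For functions of $w$ alone, the first holds because the weight of an outgoing velocity is at most $m(w)m(w_*)$. The second follows from Cauchy–Schwarz in $(w_*,\omega)$ and the collision involution. Both hold separately for the gain part $Q^+$ and the loss part. Then (11) and (12) give (17).

The next lemma is a version of the splitting in [10].

**Lemma 4.** *For each $a>0$ there is an integral operator $A$ in $w$, with $C_c^\infty$ kernel, such that*

$$
|(K-A)h|_0\le\tfrac{\nu_0}{16}|h|_+,\qquad |2Q^+(M,h)|_0\le\tfrac{\nu_0}{16}|h|_++C|h|_0 .\tag{18}
$$

*For small $\epsilon$,*

$$
\|(K-A)h\|_X\le\tfrac{\nu_0}8\|h\|_{X_+},\qquad\|Ah\|_{\mathcal H}\le C\|h\|_X.\tag{19}
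$$

*Proof.* Let $(w_*',z')$ result from a collision of $(w_*,z)$. Then

$$
\int|k(w,w_*)|m(w)\,dw\le\iint|(w_*-z)\cdot\omega|\,M(z)\,[m(w_*')+m(z')+m(z)]\,dz\,d\omega .
$$

The same bound holds for the kernel of $2Q^+(M,\cdot)$. If $\psi$ is the angle between $w_*$ and $\omega$, then

$$
|w_*'|\le|w_*|\sin\psi+|z|,\qquad |z'|\le|w_*||\cos\psi|+|z| .
$$

By dominated convergence, the double integral is $o(\langle w_*\rangle m(w_*))$ as $|w_*|\to\infty$. This proves the second part of (18). It also allows us to cut off large $w_*$ in $k$.

For bounded $w_*$, the same formula with $m^2$ in place of $m$ shows that large $w$ contribute uniformly little. So does a small neighbourhood of the integrable singularity $w=w_*$. Removing these three regions by smooth cutoffs defines $A$ and proves (18).

By (11), each term of $[Z^\gamma,K]h$ contains a derivative $(\epsilon\partial_w)^iM$ with $i\ne0$. Thus $|[Z^\gamma,K]h|_0\le C\epsilon\|h\|_{X_+}$. The same holds for $[Z^\gamma,A]$, after moving the $w$-derivatives onto the kernel. This gives the first part of (19). The second part holds because the kernel of $A$ is in $C_c^\infty$. ∎

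**Notation.** From now on, $h=O(\phi(t))$ means that each of the following seminorms is at most $C\phi(t)$, uniformly in $\epsilon$ and $\eta$:

- $|Z^\gamma h|_0$ for all $\gamma$ and $a$, if $h=h(x,w)$;
- $\|mZ^\gamma h\|_{L^2}$ for all $\gamma$ and $a$, if $h=h(x,v)$;
- all Sobolev norms, if $h=h(x)$.

Write $\mathcal T=w\cdot\nabla_x$. By the preceding estimates, the operators $P$, $\mathcal T$, $Q$, $\mathcal R$, $\epsilon^{-1}\mathcal R(M,\cdot)$ and $\delta^{-1}\mathcal D$ map $O(1)$ arguments to $O(1)$.

**Lemma 5.** *If $h=O(1)$ and $Ph=0$, then $e^{-\tau L}h=O((1+\tau)^{-2})$. Hence $L^{-1}h=\int_0^\infty e^{-\tau L}h\,d\tau=O(1)$.*

*Proof.* Fix $a$ and put $L_0=\nu-(K-A)$, so that $L=L_0-A$. By (18), Duhamel iteration around $e^{-\tau\nu}$ defines $e^{-\tau L_0}$, and this semigroup decays exponentially in $|\cdot|_0$. Moreover,

$$
e^{-\tau L}h=e^{-\tau L_0}h+\int_0^\tau e^{-(\tau-\tau')L}Ae^{-\tau'L_0}h\,d\tau'.
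$$

Apply $P^\perp$, which fixes the left side. Since $A$ maps into the Gaussian space, (16) gives exponential decay of $|e^{-\tau L}h|_0$, for every $a$.

Derivatives in $x$ commute with $L$. By (11), $h_i=(\epsilon\partial_w)^ie^{-\tau L}h$ solves

$$
(\partial_\tau+L)h_i=2\sum_{0\ne l\le i}\binom il Q\big((\epsilon\partial_w)^lM,h_{i-l}\big),
$$

as one justifies by difference quotients. The source is annihilated by $P$. By induction on $|i|$, it decays exponentially for every $a$. Duhamel's formula gives the same decay for $P^\perp h_i$. Integration by parts gives $|Ph_i|_0\le C|h_0|_0$. ∎

## 4. An approximate solution

In this section $b(s)=|s|$, and $(F,u,\theta)$ is the solution in the Theorem.

**Lemma 6.** *Let $U=(\rho_U,u_U,\theta_U)=O(1)$ and $\mathcal R_U=\epsilon^{-1}\mathcal R(M+\epsilon U,F)$. Then $\mathcal R_U=O(1)$, and*

$$
\eta^{-1}\mathcal D(F,M+\epsilon U)=\kappa\nabla_v\cdot((v-u_U)F)+\kappa\frac\eta{\epsilon^2}\Delta_vF+O(\epsilon),\tag{20}
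$$

$$
P\mathcal R_U=\big(0,\ \kappa(j-nu_U),\ 0\big)+O(\epsilon).\tag{21}
$$

*Proof.* The bound on $\mathcal R_U$ is Lemma 1. Put $f=M+\epsilon U$ and substitute $w=z+\epsilon v$ in (8), so that $s=z\cdot\omega$:

$$
\mathcal D(F,f)=\iint f(z+\epsilon v)\,|s|\,[\lambda^2F(v-\beta\delta s\omega)-F(v)]\,dz\,d\omega .
$$

The kernel no longer depends on $v$. Since $\eta^2+\eta\delta+\delta^3\le C\eta\epsilon$, Taylor's formula gives

$$
\begin{aligned}
\lambda^2F(v-\beta\delta s\omega)-F(v)&=4\eta F-2\delta s\,\omega\cdot\nabla_vF+2\delta^2s^2(\omega\cdot\nabla_v)^2F+\eta\epsilon\,\varrho_1,\\
f(z+\epsilon v)&=M(z)+\epsilon\,[U(z)-z\cdot v\,M(z)]+\epsilon^2\varrho_2 .
\end{aligned}
$$

The remainder $\varrho_1$ consists of powers of $s$ times averages of derivatives of $F$ at points within $3\delta|z|$ of $v$. The remainder $\varrho_2$ and its $(x,v)$-derivatives are bounded by $C_k\langle v\rangle^2e^{-k|z|+k\epsilon|v|}$ for every $k$. Since $F$ has all exponential moments, these remainders can be integrated in every seminorm.

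The integral of $|s|s\,\omega$ against an even function of $z$ vanishes. In addition,

$$
\iint M|s|=\frac{3\kappa}4,\qquad\iint M|s|s\;\omega\otimes z=\iint M|s|^3\,\omega\otimes\omega=\frac\kappa2I .
$$

Multiplying the two expansions, we get

$$
\mathcal D(F,f)=\kappa\big[3\eta F+\delta\epsilon\,(v-u_U)\cdot\nabla_vF+\delta^2\Delta_vF\big]+O(\eta\epsilon),
$$

which is (20). By (7), $\int\mathcal R_U\,dw=0$ and

$$
\int w\mathcal R_U\,dw=-\int v\,\eta^{-1}\mathcal D\,dv,\qquad\int|w|^2\mathcal R_U\,dw=-\epsilon\int|v|^2\eta^{-1}\mathcal D\,dv .
$$

Inserting (20) gives (21). ∎

For a function $g_a$, define the residuals

$$
\begin{aligned}
e_1&=(\partial_t+v\cdot\nabla_x)F-\eta^{-1}\mathcal D(F,M+\epsilon g_a),\\
e_2&=(\partial_t+\epsilon^{-1}\mathcal T+\epsilon^{-2}L)g_a-\epsilon^{-1}Q(g_a,g_a)-\epsilon^{-1}\mathcal R(M+\epsilon g_a,F).
\end{aligned}
$$

**Proposition 7.** *There is $g_a=U+h_a$, with $U\in\ker L$ and $U=O(1)$, such that*

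$$
U=(-\theta,u,\theta)+W+O(\epsilon),\qquad h_a=g_\ell+O(\epsilon),\qquad g_a(0)=g_{in}+O(\epsilon),\tag{22}
$$

$$
\int_0^T\big(\|e_1\|_Y+\|e_2\|_X\big)dt\le C\Big(\epsilon|\log\epsilon|+\Big|\frac\eta{\epsilon^2}-\sigma\Big|\Big).\tag{23}
$$

*The functions $W$ and $g_\ell$ have the properties stated in the Theorem. The logarithm is absent if $W=0$.*

*Proof.* **Fluid operators.** For $U=(\rho,u,\theta)\in\ker L$ we have the classical identities [3]

$$
P^\perp\mathcal TU=(\mathsf A:\nabla u+\mathsf B\cdot\nabla\theta)M,\qquad L^{-1}Q(U,U)=\tfrac12P^\perp(U^2/M).
$$

Taking moments gives

$$
\begin{aligned}
\mathcal AU&:=P\mathcal TU=\big(\nabla\cdot u,\ \nabla(\rho+\theta),\ \tfrac23\nabla\cdot u\big),\\
\mathcal N(U)&:=P\mathcal TL^{-1}Q(U,U)=\big(0,\ \nabla\cdot(u\otimes u)-\tfrac13\nabla|u|^2,\ \tfrac53\nabla\cdot(u\theta)\big),\\
\mathcal VU&:=P\mathcal TL^{-1}P^\perp\mathcal TU=\big(0,\ \nu_*(\Delta u+\tfrac13\nabla\nabla\cdot u),\ \tfrac53\kappa_*\Delta\theta\big).
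\end{aligned}
$$

**The incompressible part.** For the solution of (3), put

$$
U_0=(-\theta,u,\theta),\qquad U_1=\big(q+\tfrac13|u|^2,\ \kappa_*\nabla\theta-u\theta,\ 0\big).
$$

Then $\mathcal AU_0=0$, and direct substitution gives

$$
\partial_tU_0+\mathcal AU_1+\mathcal N(U_0)-\mathcal VU_0=(0,\kappa(j-nu),0).
$$

We check that the pressure $q=\Delta^{-1}\nabla\cdot[\kappa(j-nu)-\nabla\cdot(u\otimes u)]$ and its time derivatives are $O(1)$. Only low frequencies are at issue. The product $nu$ and its time derivatives lie in $L^1\cap L^2\subset\dot H^{-1}$. Also $j(0)\in\dot H^{-1}$ and

$$
\partial_tj+\kappa j=\kappa nu-\nabla\cdot\int v\otimes v\,F\,dv .
$$

So $j$ and its time derivatives lie in $\dot H^{-1}$ too, as required.

**The acoustic part.** Let $c_s=\sqrt{5/3}$. The symbol of $\mathcal A$ has the eigenvalue $0$ and the simple eigenvalues $\pm ic_s|\xi|$, with eigenvectors $(1,\pm c_s\xi/|\xi|,\frac23)$. Let $\Pi_0,\Pi_\pm$ be the corresponding orthogonal projections.

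Condition (4) says that $U_0(0)=\Pi_0Pg_{in}$. The two conditions at the end of the Theorem say that $\Pi_\pm Pg_{in}=0$. One computes $\Pi_\pm\mathcal V\Pi_\pm=d_*\Delta\Pi_\pm$, with $d_*=(2\nu_*+\kappa_*)/3$. Define

$$
W_\pm=e^{\mp ic_st|\nabla|/\epsilon+d_*t\Delta}\,\Pi_\pm Pg_{in},\qquad W=W_++W_-,
$$

$$
W_1=\sum_\pm(\mathcal A\mp ic_s|\nabla|)^{-1}(\mathcal V-d_*\Delta)W_\pm .
$$

The inverse is taken on $\ker\Pi_\pm$, which contains $(\mathcal V-d_*\Delta)W_\pm$. The resulting multiplier is homogeneous of degree one. Thus $W$ and $W_1$ are $O(1)$. They are real, and

$$
(\partial_t+\epsilon^{-1}\mathcal A-\mathcal V)(W+\epsilon W_1)=O(\epsilon).
$$

The dispersive estimate for the wave equation [1, Ch. 8] states that, on dyadic blocks,

$$
\|e^{i\tau|\nabla|}\dot\Delta_l\psi\|_{L^\infty}\le C2^{3l}(1+2^l|\tau|)^{-1}\|\dot\Delta_l\psi\|_{L^1}.
$$

The projections $\Pi_\pm$ are uniformly bounded on $L^1$ on each block, and $Pg_{in}$ is Schwartz. Summing over $l$ gives $\|W(t)\|_{W^{k,\infty}}\le C_k(1+t/\epsilon)^{-1}$ for every $k$.

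Set $U=U_0+W+\epsilon(U_1+W_1)$. Let $\phi(t)=\epsilon+(1+t/\epsilon)^{-1}$, or $\phi=\epsilon$ if $W=0$. A product of $W$ with an $O(1)$ function is $O(\phi)$. Therefore

$$
\partial_tU+\epsilon^{-1}\mathcal AU+\mathcal N(U)-\mathcal VU=(0,\kappa(j-nu_U),0)+O(\phi).\tag{24}
$$

Also $(\epsilon\partial_t)^lU=O(1)$ for every $l$.

**Kinetic correctors.** Define

$$
g_1=L^{-1}\big(Q(U,U)-P^\perp\mathcal TU\big),\qquad
J=\epsilon\partial_tg_1+P^\perp\mathcal Tg_1-2Q(U,g_1)-P^\perp\mathcal R_U .
$$

Then $PJ=0$. By Lemmas 1 and 5, the functions $g_1$, $J$ and $\epsilon\partial_tJ$ are $O(1)$. The gas residual of $U+\epsilon g_1$ equals

$$
\big[\partial_tU+\epsilon^{-1}\mathcal AU+\mathcal N(U)-\mathcal VU-P\mathcal R_U\big]+J+O(\epsilon).
$$

The bracket is $O(\phi)$ by (21) and (24). Now take

$$
h_a=\epsilon g_1-\epsilon^2L^{-1}J+g_\ell .
$$

The second term changes the residual by $-J+O(\epsilon)$. The third satisfies $(\partial_t+\epsilon^{-2}L)g_\ell=0$, and $g_\ell=O((1+t/\epsilon^2)^{-2})$ by Lemma 5. Hence

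$$
e_2=O\big(\phi+\epsilon^{-1}(1+t/\epsilon^2)^{-2}\big).
$$

By (3) and (20),

$$
e_1=\kappa(u_U-u)\cdot\nabla_vF+\kappa\Big(\sigma-\frac\eta{\epsilon^2}\Big)\Delta_vF-\delta^{-1}\mathcal D(F,h_a)+O(\epsilon).
$$

This is $O\big(\phi+|\sigma-\eta/\epsilon^2|+(1+t/\epsilon^2)^{-2}\big)$. Integration in time gives (23), and (22) holds by construction. ∎

## 5. Proof of the Theorem

We first solve (1) with the cross kernel $\min(|s|,N)$, and denote the solution by $(F^N,f^N)$. We keep the same $g_a$. By the crude bounds, truncation changes the residuals by at most $C_{\epsilon,\eta}/N$ in $Y\times X$. So (23) still holds for all sufficiently large $N$.

Seek

$$
F^N=F+G,\qquad f^N=M+\epsilon g^N,\qquad g^N=g_a+r,\qquad r=r_1+r_2 .
$$

It suffices to solve

$$
(\partial_t+v\cdot\nabla_x)G=\eta^{-1}\mathcal D(G,f^N)+\delta^{-1}\mathcal D(F,r)-e_1,\tag{25}
$$

$$
\begin{aligned}
(\partial_t+\epsilon^{-1}\mathcal T+\epsilon^{-2}\nu)r_1={}&\epsilon^{-2}(K-A)r_1+\epsilon^{-1}Q(2g_a+2r_2+r_1,r_1)+2\epsilon^{-1}Q(h_a,r_2)\\
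&+\epsilon^{-1}\mathcal R(M,G)+\mathcal R(g_a,G)+\mathcal R(r,F+G)-e_2,
\end{aligned}\tag{26}
$$

$$
(\partial_t+\epsilon^{-1}\mathcal T+\epsilon^{-2}L)r_2=\epsilon^{-1}Q(2U+r_2,r_2)+\epsilon^{-2}Ar_1.\tag{27}
$$

The data are $G(0)=F^\epsilon_{in}-F_{in}$, $r_1(0)=g^\epsilon_{in}-g_a(0)$ and $r_2(0)=0$. They have size at most $C\mathcal E$ in $Y\times X\times\mathcal H$. We work on a time interval on which

$$
\|G\|_Y+\|r_1\|_X+\|r_2\|_{\mathcal H}\le1.\tag{28}
$$

On this interval $\|g^N\|_X\le C$, and hence $\sup_x\|mg^N\|_{L^1_w}\le C$.

### Step 1. Local existence

Move $\epsilon^{-2}Kr_2$ to the right of (27). The left sides are then transport operators, solved along characteristics. On an interval of length $t_0$, use the norms $\|G\|_{L^\infty Y}$ and

$$
[r_1]=\max\big(\|r_1\|_{L^\infty X},\ \nu_0\epsilon^{-2}\|r_1\|_{L^1X_+}\big),\qquad[r_2]=\|r_2\|_{L^\infty\mathcal H}+\epsilon^{-1}\|r_2\|_{L^2\mathcal H_+}.
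$$

For small $\epsilon$, the damped transport equations with sources $S$ and $S'+S''$ satisfy

$$
[r_1]\le2\big(\|r_1(0)\|_X+\|S\|_{L^1X}\big),\qquad[r_2]\le C\big(\|r_2(0)\|_{\mathcal H}+\|S'\|_{L^1\mathcal H}+\epsilon\|S''\|_{L^2\mathcal H_-}\big).
$$

Consider the solution map on a ball of fixed large radius. Its Lipschitz constant has three contributions.

- The term $\epsilon^{-2}(K-A)r_1$ contributes at most $1/4$, by (19).
- The terms $\epsilon^{-1}Q(\cdot,r_1)$ and $\epsilon^{-1}Q(2U+r_2,r_2)$ contribute $C\epsilon$, by (17).
- All other terms are bounded linear or bilinear maps on $Y\times X\times\mathcal H$, because $N<\infty$. They contribute $C_{\epsilon,\eta,N}\,t_0$.

The contraction principle gives a solution, continuous in $Y\times X\times\mathcal H$, from any data obeying (28). The time $t_0$ depends on $\epsilon,\eta,N$ but not on these data. So the solution continues as long as (28) holds.

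### Step 2. Positivity

Let $F_-$ and $f_-$ be the negative parts of $F^N$ and $f^N$. Since $f_-\le\epsilon|g^N|$, the norm $|f_-|_0$ is finite. Write $Q(f^N,f^N)=Q^+(f^N,f^N)-\nu_ff^N$, where $\nu_f\ge(\nu_0-C\epsilon)\langle w\rangle$. Along characteristics,

$$
\begin{aligned}
(\partial_t+\epsilon^{-1}\mathcal T+\epsilon^{-2}\nu_f)f_-&\le2\epsilon^{-2}Q^+(M+\epsilon|g^N|,f_-)+\mathcal R^+(f_-,|F^N|)+\mathcal R^+(|f^N|,F_-)+C_Nf_-,\\
(\partial_t+v\cdot\nabla_x)F_-&\le\eta^{-1}\big[\mathcal D^+(F_-,|f^N|)+\mathcal D^+(|F^N|,f_-)+C_NF_-\big].
\end{aligned}
$$

Use (18), the undifferentiated form of (17), and the crude bounds. The terms containing $|f_-|_+$ are absorbed by $\nu_f$. Thus $z=|f_-|_0+\|mF_-\|_{L^2}$ satisfies

$$
z'\le C_{\epsilon,\eta,N}\,(1+\|g^N\|_{X_+})\,z,\qquad z(0)=0 .
$$

The coefficient is integrable in time by Step 1. Hence $F^N\ge0$ and $f^N\ge0$.

### Step 3. Estimates uniform in $\epsilon$, $\eta$ and $N$

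*The particles.* Apply $Z^\gamma$ to (25), for $|\gamma|\le3$, and test with $m^2Z^\gamma G$. By Step 2, Lemma 3 applies at each $x$ to the term $\eta^{-1}\mathcal D(Z^\gamma G,f^N)$.

The other terms from (11) are $\eta^{-1}\mathcal D(Z^{\gamma'}G,Z^{\gamma''}f^N)$ with $\gamma''\ne0$. In these, $Z^{\gamma''}f^N=Z^{\gamma''}M+\epsilon Z^{\gamma''}g^N$ carries a factor $\epsilon$. Apply Lemma 2 with $\tau=-\frac12$, and (12) with $i=2-|\gamma'|$ and $l=3-|\gamma''|$. Since $\delta\epsilon=\eta$,

$$
\eta^{-1}\|\Lambda^{-1/2}m\,\mathcal D(Z^{\gamma'}G,Z^{\gamma''}f^N)\|_{L^2}\le C\sum_{|\tilde\gamma|\le3}\|\Lambda^{1/2}mZ^{\tilde\gamma}G\|_{L^2}.
$$

The total contribution of $\eta^{-1}\mathcal D(G,f^N)$ is therefore at most

$$
\sum_{|\gamma|\le3}\iint\Big[C\Lambda-\frac c\epsilon(\Lambda-2)_+\Big]|Z^\gamma G|^2m^2\,dx\,dv\le2C\|G\|_Y^2
$$

for small $\epsilon$. Lemma 2 with $\tau=0$ and the smoothness of $F$ give $\|\delta^{-1}\mathcal D(F,r)\|_Y\le C\|r\|_X$. The transport commutators are bounded on $Y$. Hence

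$$
\frac d{dt}\|G\|_Y\le C\big(\|G\|_Y+\|r_1\|_X+\|r_2\|_{\mathcal H}\big)+\|e_1\|_Y.\tag{29}
$$

*The damped part.* Apply $Z^\gamma$ to (26), take the $L^2_x$ norm at fixed $w$, and integrate against $m$. The term with $K-A$ is controlled by (19). By (13), (17) and (28), the commutators and the other terms containing $r_1$ are at most $C\epsilon^{-1}\|r_1\|_{X_+}$. Put $\zeta(t)=1+\epsilon^{-1}\|h_a(t)\|_{X_+}$. For small $\epsilon$,

$$
\frac d{dt}\|r_1\|_X+\frac{\nu_0}{2\epsilon^2}\|r_1\|_{X_+}\le C\zeta\|r_2\|_{\mathcal H}+C\|G\|_Y+\|e_2\|_X.\tag{30}
$$

The coefficient of $\|G\|_Y$ is bounded because of the cancellation in (13). By (22), $\int_0^T\zeta\,dt\le C$.

*The Gaussian part.* By (11),

$$
(\partial_t+\epsilon^{-1}\mathcal T+\epsilon^{-2}L)Z^\gamma r_2=\epsilon^{-1}S_\gamma+\epsilon^{-2}Z^\gamma Ar_1-[Z^\gamma,\epsilon^{-1}\mathcal T]r_2,
$$

where

$$
S_\gamma=Z^\gamma Q(2U+r_2,r_2)+2\sum_{0\ne\gamma'\le\gamma}\binom\gamma{\gamma'}Q(\epsilon^{-1}Z^{\gamma'}M,Z^{\gamma-\gamma'}r_2).
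$$

This is a sum of values of $Q$, so $PS_\gamma=0$. By (17) and (28),

$$
\|\langle w\rangle^{-1/2}M^{-1/2}S_\gamma\|_{L^2}\le C\|r_2\|_{\mathcal H_+}.
$$

Let $\mathsf d^2=\sum_{|\gamma|\le3}\|\langle w\rangle^{1/2}M^{-1/2}P^\perp Z^\gamma r_2\|_{L^2}^2$. Then $\|r_2\|_{\mathcal H_+}\le C\|r_2\|_{\mathcal H}+\mathsf d$. By (16) and (19),

$$
\frac12\frac d{dt}\|r_2\|^2_{\mathcal H}+\frac c{\epsilon^2}\mathsf d^2\le\frac C\epsilon\big(\|r_2\|_{\mathcal H}+\mathsf d\big)\mathsf d+C\|r_2\|_{\mathcal H}^2+\frac C{\epsilon^2}\|r_1\|_X\|r_2\|_{\mathcal H}.
$$

For small $\epsilon$, Young's inequality gives

$$
\frac d{dt}\|r_2\|_{\mathcal H}\le C\|r_2\|_{\mathcal H}+C\epsilon^{-2}\|r_1\|_X.\tag{31}
$$

*Closing the estimate.* Let $\mathsf y=\|G\|_Y+C_1\|r_1\|_X+\|r_2\|_{\mathcal H}$. Choose $C_1\ge1$ so that the damping in (30) absorbs the last term of (31). Then

$$
\mathsf y'\le C\zeta\,\mathsf y+C\big(\|e_1\|_Y+\|e_2\|_X\big).
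$$

Gronwall's lemma and (23) give $\mathsf y\le C\mathcal E$. For small $c_0$ this is at most $1/2$, which improves (28). So the truncated solution exists on $[0,T]$. By (22) it satisfies (5), uniformly in large $N$.

### Step 4. Removal of the truncation, and uniqueness

Fix $\epsilon$ and $\eta$. Consider two nonnegative solutions with the same data that satisfy (5), with truncation levels $N\le N'\le\infty$. Put $\tilde G=F^N-F^{N'}$ and $\tilde r=g^N-g^{N'}$.

We estimate these differences with $a=\frac12$ and without derivatives. The bounds (5), which have $a=1$, then control every polynomial loss of weight on the solutions themselves. With subscripts indicating the truncation,

$$
(\partial_t+v\cdot\nabla_x)\tilde G=\eta^{-1}\mathcal D_N(\tilde G,f^N)+\delta^{-1}\mathcal D_N(F^{N'},\tilde r)+\eta^{-1}(\mathcal D_N-\mathcal D_{N'})(F^{N'},f^{N'}).
$$

Use Lemma 3 for the first term. For the second, use Lemma 2 with $F^{N'}$ and $\nabla_vF^{N'}$ in $H^2_x$. For the third, use the crude bounds. Likewise,

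$$
\begin{aligned}
(\partial_t+\epsilon^{-1}\mathcal T+\epsilon^{-2}\nu)\tilde r={}&\epsilon^{-2}K\tilde r+\epsilon^{-1}Q(g^N+g^{N'},\tilde r)+\mathcal R_N(\tilde r,F^N)\\
&+\epsilon^{-1}\mathcal R_N(f^{N'},\tilde G)+\epsilon^{-1}(\mathcal R_N-\mathcal R_{N'})(f^{N'},F^{N'}).
\end{aligned}
$$

By (18), the undifferentiated form of (17), and Lemma 1, the coefficient of $|\tilde r|_+$ on the right is at most $\epsilon^{-2}(\nu_0/16+C\epsilon)$. It is absorbed by the damping. Thus $z=\|m\tilde G\|_{L^2}+|\tilde r|_0$ satisfies

$$
z'\le C_{\epsilon,\eta}\,(z+1/N),\qquad z(0)=0 .
$$

The truncated solutions therefore form a Cauchy sequence in these norms, uniformly on $[0,T]$. Their limit is nonnegative. It solves (1), because the uniform bounds allow passage to the limit in each bilinear term. It satisfies (5) by weak lower semicontinuity and Fatou's lemma.

Taking $N=N'=\infty$ in the same estimate gives uniqueness. The improvement for $W=0$ follows from the last sentence of Proposition 7. ∎

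## References

1. H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
2. E. Bernard, L. Desvillettes, F. Golse, V. Ricci, A derivation of the Vlasov–Navier–Stokes model for aerosol flows from kinetic theory, *Commun. Math. Sci.* 15 (2017), 1703–1741.
3. C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations I, *J. Stat. Phys.* 63 (1991), 323–344.
4. M. Briant, S. Merino-Aceituno, C. Mouhot, From Boltzmann to incompressible Navier–Stokes in Sobolev spaces with polynomial weight, arXiv:1412.4653.
5. R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, *Comm. Pure Appl. Math.* 33 (1980), 651–666.
6. F. Charles, L. Desvillettes, Small mass ratio limit of Boltzmann equations in the context of the study of evolution of dust particles in a rarefied atmosphere, *J. Stat. Phys.* 137 (2009).
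7. C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
8. I. Gallagher, I. Tristani, On the convergence of smooth solutions from Boltzmann to Navier–Stokes, *Ann. H. Lebesgue* 3 (2020); P. Gervais, On the convergence from Boltzmann to Navier–Stokes–Fourier for general initial data, arXiv:2201.02825.
9. L. Goudenège, C. Olivera, G. Planas, A. Richard, Quantitative approximation of the Vlasov(–Fokker–Planck)–Navier–Stokes system by stochastic particle systems, arXiv:2604.18871.
10. M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential H-theorem, *Mém. Soc. Math. Fr.* 153 (2017).
11. D. Han-Kwan, D. Michel, On hydrodynamic limits of the Vlasov–Navier–Stokes system, *Mem. Amer. Math. Soc.* (2024).
12. R. M. Höfer, A. Mecherbet, R. Schubert, Derivation of the monokinetic Vlasov–Stokes equations, arXiv:2511.14612.
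13. S. Li, L. Xiong, A rigorous derivation of the Vlasov–Navier–Stokes model from multicomponent Boltzmann equations, arXiv:2608.27864.
14. A. Sotirov, S.-H. Yu, On the Boltzmann diffusion of two gases, arXiv preprint, October 2005.
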